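\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hb}{\overline H}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\lc}{\mathsf c}
\newcommand{\ls}{\mathsf s}
\newcommand{\len}{\operatorname{length}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Prescribing the effective Hamiltonian]{Prescribing the effective Hamiltonian\\ of the eikonal equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $u_\lambda$ solves the discounted equation $\lambda u_\lambda+a(x)|P+d_xu_\lambda|=0$ on the torus $\T^n$, then $-\lambda u_\lambda$ converges, as $\lambda\to0$, to a norm $\Hb(P)$, the effective Hamiltonian. We prove that, when $n$ exceeds an absolute constant, every smooth strongly convex norm is obtained exactly in this way from a positive $C^\infty$ function $a$. More generally, on any compact manifold of such a dimension, every smooth strongly convex norm on the first homology is the stable norm of a smooth metric in any given conformal class. The statement fails for norms of class $C^k$, for every finite $k$.
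\end{abstract}
\maketitle

\section{Introduction}

Lions, Papanicolaou and Varadhan \cite{LPV} homogenized periodic Hamilton--Jacobi equations by letting a discount factor tend to zero. The model case is a front moving with normal speed $a(x)>0$. On a compact connected Riemannian manifold $(M,g_0)$ without boundary, the discounted equation is then
\[
\lambda u_\lambda+a(x)\,|\omega_P(x)+d_xu_\lambda|=0,
\]
where $\omega_P$ is a closed $1$-form with class $P\in H^1(M;\R)$. By the theorem of Davini, Fathi, Iturriaga and Zavidovique \cite{DFIZ},
\[
u_\lambda=-\Hb_a(P)/\lambda+u_0+o(1)\qquad\text{as }\lambda\to0,
\]
where $u_0$ is a particular solution of the critical equation
\begin{equation}\label{critical}
a(x)\,|\omega_P(x)+d_xu|=\Hb_a(P).
\end{equation}
They also identify $u_0$ in terms of Mather measures.

The leading coefficient $\Hb_a$, the \emph{effective Hamiltonian}, is far less understood, although it is the only term that survives homogenization. It is a norm, dual to the stable norm of the metric $a^{-2}g_0$. The \emph{realization problem} asks which norms occur; see \cite{BIK,BB,LTY,JTY}. In this paper we solve it for smooth strongly convex norms in high dimension. We call a norm $F$ \emph{smooth and strongly convex} if, away from the origin, $F^2$ is $C^\infty$ with positive definite Hessian.

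\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Let $(M,g_0)$ have dimension $n\ge n_0$, and let $F$ be a smooth strongly convex norm on $H^1(M;\R)$. Then there is a $C^\infty$ function $a:M\to(0,+\infty)$ such that
\[
\Hb_a(P)=F(P)\qquad\text{for every }P\in H^1(M;\R).
\]
In particular, for $n\geq n_0$ and every such norm on $\R^n$, the equation $u_t+F(Du)=0$ is the homogenized limit of $u_t+a(x/\eps)|Du|=0$ for some smooth positive $\Z^n$-periodic function $a$.
\end{theorem}

Note that $n_0$ depends neither on $F$ nor on the first Betti number of $M$. One can take $n_0=10^9$, and $n_0=6\cdot10^4$ if the conformal class is not prescribed. We have not tried to optimize these numbers. Some restriction is needed: a metric on $\T^2$ with differentiable stable norm is flat \cite{Bangert}, so only Euclidean norms $F$ occur there. The intermediate dimensions are not settled here.

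On $\T^2$, a differentiable stable norm forces the critical equation to have classical solutions; see also \cite{MS}. The opposite happens in our examples, and the selection of $u_0$ is a nontrivial one for every $P\neq0$.

\begin{prop}\label{solutions}
If $\dim H^1(M;\R)\geq2$, the function $a$ in Theorem \ref{main} can be chosen so that, for every $P\ne0$:
\begin{enumerate}
\item[\rm(i)] the projected Aubry set lies in a fixed submanifold, whose dimension is an absolute constant;
\item[\rm(ii)] equation \eqref{critical} has two viscosity solutions that do not differ by a constant, and has no $C^1$ solution.
\end{enumerate}
\end{prop}

Infinite smoothness of $F$ cannot be replaced by any finite order.

\begin{prop}\label{meagre}
Let $\dim H^1(M;\R)\ge2$ and $2\le k<\infty$. Among strongly convex norms of class $C^k$, those dual to the stable norm of a smooth metric on $M$ form a meagre set.
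\end{prop}

The closest earlier results concern polytopes. Starting from Hedlund's example \cite{Hedlund}, Babenko and Balacheff \cite{BB}, Jotz \cite{Jotz}, and Jing, Tran and Yu \cite{JTY} realized, in dimension $n\ge3$, all symmetric polytopes with vertices in rational directions as stable unit balls. Burago, Ivanov and Kleiner \cite{BIK} found an obstruction at irrational corners. Even the case $F(P)=|P|$ with nonconstant $a$ is recorded as an open question in \cite{MTY}, and Marques, Neves and Sun \cite{MNS} proved that the stable norm of a flat torus is locally rigid. We know of no earlier Riemannian torus whose stable norm is smooth, strongly convex and not Euclidean. For stationary ergodic passage times on a lattice, where no finite-dimensional constraint is present, every norm occurs \cite{HM}.

As in Hedlund's example, we confine the minimizing curves to finitely many tubes. Our tubes branch and merge, and the position of a curve in a cross-section serves as the memory of a machine. A curve pays in length for the homology classes it chooses, and the machine refunds what the triangle inequality allows. The main difficulty is that the memory must have bounded dimension, so it cannot store the accumulated homology class. In \S\ref{s:verify} we show that a few residues of that class are enough. In \S\ref{s:machine} we implement this by affine maps and a smooth potential, in such a way that tampering with the memory costs more than it gains. The metric is built in \S\ref{s:metric}, and the two propositions are proved in \S\ref{s:last}. An appendix treats the orbits of the machine.

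Several ideas are borrowed. Stacks are coded by affine maps as in Moore \cite{Moore}. Our machine is a Tower of Hanoi that simulates itself, in the spirit of the aperiodic machines of \cite{BCN} and of the reliable automata of G\'acs \cite{Gacs}. Prescribing an asymptotic invariant by an embedded computation recalls Hochman and Meyerovitch \cite{HoM}. Saving memory by Chinese remaindering is standard in complexity theory, see \cite{BCH}.

\section{Preliminaries}

We choose $\omega_P$ linear in $P$. The number $\Hb_a(P)$ is the least $c$ for which some Lipschitz function $u$ satisfies $a|\omega_P+du|\le c$ almost everywhere. Such a subsolution satisfies
\begin{equation}\label{dominated}
u(x')-u(x)+\int_\gamma\omega_P\le c\,\len_{a^{-2}g_0}(\gamma)
\end{equation}
for every Lipschitz curve $\gamma$ from $x$ to $x'$; see \cite{FS,DFIZ}.

If the first Betti number is at most $1$, a constant $a$ proves Theorem \ref{main}. So we identify $H_1(M;\Z)$ modulo torsion with $\Z^{d+1}$, where $d\ge1$. We write $\|\cdot\|$ for the norm on $\R^{d+1}$ dual to $F$. By the Legendre transform, it is also smooth and strongly convex.

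We will use Gromov's form of the Nash embedding theorem \cite[\S3.1.7]{Gromov}.

\begin{theorem}\label{nash}
Let $Y$ be a closed smooth Riemannian manifold of dimension $m$, and let $n\ge(m+2)(m+3)/2$. Every smooth map $Y\to(M,g_0)$ that strictly shortens nonzero tangent vectors is a uniform limit of $C^\infty$ isometric embeddings.
\end{theorem}

The next lemma computes a smooth function modulo $1$ from small residues of its argument. It is the only place where we need all the derivatives of $F$.

\begin{lemma}\label{residues}
Let $f_1,\dots,f_r$ be $C^\infty$ on $[-3,3]^d$. There is a nondecreasing unbounded integer function $J(T)=T^{o(1)}$ with the following property for large $T$. For every $f=\sum c_if_i$ with $|c_i|\le T^3$, there are maps $\phi_\mu:(\Z/\mu\Z)^d\to\R/\Z$ such that
\[
\operatorname{dist}_{\R/\Z}\Big(f(N/T),\ \sum_{\mu=1}^{J(T)}\phi_\mu(N\bmod\mu)\Big)\le\frac1T
\qquad\text{for all }N\in\Z^d\cap[-3T,3T]^d .
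\]
\end{lemma}

\begin{proof}
By Jackson's theorem, each $f_i$ is within $T^{-5}$ of a polynomial of degree $\nu=T^{o(1)}$. Hence $f(N/T)$ is within $rT^{-2}$ of a real polynomial in $N$ of degree at most $\nu$. Round its coefficients to multiples of $1/E$, where $E=\operatorname{lcm}(1,\dots,J)$. The new error is at most $(\nu+1)^d(3T)^\nu/E$. Since $E\geq2^J$ for large $J$, this is below $T^{-2}$ for a suitable $J=O(\nu\log T)$. The rounded polynomial is $\Pi/E$, where $\Pi$ has integer coefficients. The integers $E/\mu$, $\mu\le J$, have no common factor, so $1/E=\sum k_\mu/\mu$ with $k_\mu\in\Z$. Take $\phi_\mu=k_\mu\Pi/\mu$.
\end{proof}

We also need a variant of the decomposition of Motzkin and Wasow \cite{MW}.

\begin{lemma}\label{frame}
Let $Q(x)$ be a positive definite symmetric matrix depending smoothly on $x\in[-3,3]^d$. There are $w_1,\dots,w_G\in\Z^d$, including $0$ and the basis vectors $e_i$, and smooth positive functions $\alpha_1,\dots,\alpha_G$, such that
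\[
Q^{-1}=\sum_j\alpha_j\,w_j\otimes w_j,\qquad\sum_jw_j=\sum_j\alpha_jw_j=0,
\]
and $|\alpha_j\,w_j\cdot Q\delta|\le|\delta|_\infty/(4G)$ for all $j$ and all $\delta\in\R^d$.
\end{lemma}

\begin{proof}
By compactness, all the matrices $Q(x)^{-1}$ lie in the interior of a cone spanned by finitely many $v\otimes v$, with $v\in\Z^d$. We include the $e_i$ among these $v$. An interior point is a combination with positive coefficients. These can be chosen smoothly in $x$, first locally and then by a partition of unity. Thus $Q^{-1}=\sum\kappa_v(x)\,v\otimes v$. For a large integer $A$, subtract $2A^{-2}$ from each $\kappa_{e_i}$. Then take the vectors $0,\pm e_i$ with weights $A^{-2}$, and the vectors $\pm Av$ with weights $A^{-2}\kappa_v/2$. The identities hold, $G$ does not depend on $A$, and $\alpha_j|w_j|=O(1/A)$.
\end{proof}

\section{Verification of the norm with little memory}\label{s:verify}

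In this section and the next we treat the directions $(\theta,1)$ with $\theta\in[-1,1]^d$. Up to sign, every direction is of this form after one of $d+1$ permutations of the coordinates. We set $\beta(x)=\|(x,1)\|$. This function is smooth on $\R^d$, and $Q=D^2\beta$ is positive definite. Let $w_j,\alpha_j$ be given by Lemma \ref{frame}. Let $J(T)$ be given by Lemma \ref{residues} for the functions $\beta$, $\partial_i\beta$, $1/\alpha_j$ and $x_i$.

We use the scales
\[
t_{k+1}=t_k+L_k,\qquad T_k=2^{80t_k},\qquad q_k=T_{k+1}/T_k=2^{80L_k},\qquad J_k=J(T_k),
\]
where the integers $t_k$ and $L_k$ satisfy
\begin{equation}\label{scales}
\begin{gathered}
L_k\le L_{k+1}\le\tfrac32L_k,\qquad\log_2t_k\le L_k\le t_k/100,\\
L_k=o(t_k),\qquad GJ_{k+1}^{11d}\le q_k .
\end{gathered}
\end{equation}
To obtain them, take $t_0$ large and $L_k=\lceil\psi(t_k)\rceil$. Here $\psi(t)=o(t)$ is a nonnegative concave nondecreasing majorant of $\log_2\big(t\,G\,J(2^{160t})^{11d}\big)$. The constants $C,K,K'$ below depend only on the norm, and $t_0$ is taken large after they are fixed.

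\subsection{Blocks and receipts}
A \emph{block of level $k$} is a pair $(N,\ell)\in\Z^d\times T_k^{-1}\Z$ with
\[
\ell\ge\|(N,T_k)\|=T_k\beta(N/T_k).
\]
One may think of a curve with class $(N,T_k)$ and length $\ell$. For $\theta\in\Theta=[-2,2]^d$, let $P_\theta$ be the differential of $\|\cdot\|$ at $(\theta,1)$. The \emph{excess} of the block is $e_\theta=\ell-P_\theta(N,T_k)$. By strong convexity,
\begin{equation}\label{excess}
e_\theta\ge\frac{\min(|N-T_k\theta|,\,T_k)^2}{CT_k}.
\end{equation}
Put $\Omega_k=q_k^2/T_k$. By \eqref{scales}, it is an integer multiple of $\Omega_{k+1}$. A \emph{receipt} of the block is any of the triples
\[
(\mu,\ N\bmod\mu J_k,\ \ell\bmod\Omega_k),\qquad1\le\mu\le J_k .
\]
Let $\ell_k(N)$ be the least multiple of $1/T_k$ that is at least $\|(N,T_k)\|+K/T_k$. We call $(N,\ell_k(N))$ a \emph{standard block}, and we put $B_k=K'q_k/T_k$.

\begin{lemma}\label{verifier}
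For suitable $K,K'$ and every $k$, there is a nondeterministic finite automaton $\mathcal V_k$ with at most $q_k^{13}$ states, as follows. It reads $q_k$ receipts of level $k$. It may then output a receipt of level $k+1$ and a \emph{refund} $\varrho\in T_{k+1}^{-1}\Z\cap[0,B_k]$, and return to its initial state. Moreover:
\begin{enumerate}
\item[\rm(i)] Let $\theta\in\Theta$. If the inputs are receipts of blocks with total excess $e<2B_k$, then the output is a receipt of a block with excess at most $e-\varrho$.
\item[\rm(ii)] Let $N'/T_{k+1}\in\Theta$. Every receipt of $(N',\ell_{k+1}(N'))$ can be output after reading receipts of standard blocks $(N_i,\ell_k(N_i))$, with
\[
\sum N_i=N',\qquad|N_i-N'/q_k|\le C,\qquad\varrho=\sum\ell_k(N_i)-\ell_{k+1}(N').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $k$, and use primes for level $k+1$.

\emph{An upper bound with separated variables.} Let $x=N/T\in[-3,3]^d$, and let $m_j\ge0$ be integers with sum $q$. Put
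\[
\tau_j=m_j-q/G,\qquad\delta=\sum_jm_jw_j=\sum_j\tau_jw_j,\qquad N'=qN+\delta,
\]
and define
\[
\Gamma=\sum_j\gamma_j(x,m_j),\qquad
\gamma_j(x,m_j)=\frac{T'}G\beta(x)+\tau_j\,D\beta(x)\cdot w_j+\frac{\tau_j^2}{2T'\alpha_j(x)} .
\]
With $\tau_j^*=\alpha_jw_j\cdot Q\delta$, Lemma \ref{frame} gives
\[
\sum\tau_j^2/\alpha_j=Q\delta\cdot\delta+\sum(\tau_j-\tau_j^*)^2/\alpha_j .
\]
The remainder in the second order expansion of $T'\beta(x+\delta/T')$ is at most $Cq^3/T'^2\le1/T'$. Therefore
\begin{equation}\label{Gamma}
\Big|\,\Gamma-\|(N',T')\|-\sum_j\frac{(\tau_j-\tau_j^*)^2}{2T'\alpha_j}\Big|\le\frac1{T'} .
\end{equation}

Suppose now that $N'$ is given as in (ii). Take $N=\lfloor N'/q\rfloor$ and $\delta=N'-qN$. Then $|\tau_j^*|\le q/(4G)$, $\sum\tau_j^*=0$ and $\sum\tau_j^*w_j=\delta$. Round the numbers $q/G+\tau^*_j$ to integers, and correct by bounded amounts those attached to the vectors $e_i$ and $0$. We obtain integers $m_j\ge q/(2G)$ with $\sum m_j=q$, $\sum m_jw_j=\delta$ and $|\tau_j-\tau_j^*|\le C$. By \eqref{Gamma} we can fix $K$ so that, for this choice,
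\begin{equation}\label{honest}
3/T'\le\ell_{k+1}(N')-\Gamma\le(K+2)/T'.
\end{equation}
The number $\sum m_j\ell_k(N+w_j)-\ell_{k+1}(N')$ is nonnegative by convexity, and at most $Cq/T$ by Taylor's formula. We fix $K'$ so that it is at most $B$.

\emph{The automaton.} It begins by guessing $z\in(\Z/J\Z)^d$ and $\mu'\le J'$. It reads its input in $G$ consecutive \emph{groups}, guessing the size $m_j\ge q/(2G)$ of group $j$ when that group starts. Group $j$ is cut into $J$ consecutive \emph{batches} $(j,\mu)$ of sizes as equal as possible. The automaton checks that:
\begin{itemize}
\item the receipts in batch $(j,\mu)$ are identical, with first entry $\mu$;
\item in group $j$, every second entry is congruent to $z+w_j$ modulo $J$;
\item in each group, the third entry is constant.
\end{itemize}
From batch $(j,\mu)$ it gets a residue $z_{j,\mu}\in(\Z/\mu\Z)^d$, by subtracting $w_j$ from the second entry.

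It then computes as if all the $z_{j,\mu}$ were residues of one vector $N$ with $N/T\in[-3,3]^d$. Apply Lemma \ref{residues} to $\gamma_j(\cdot,m_j)/\Omega$, and round the maps $\phi_\mu$ to multiples of $q^{-4}$. Adding one term per batch, the automaton finds the class modulo $\Omega$ of a number $\tilde\Gamma$ with
\[
|\tilde\Gamma-\Gamma|\le\Omega G(Jq^{-4}+T^{-1})\le1/T'.
\]
During the first group it does the same for each coordinate of $N/(\mu'J')$, rounding to multiples of $J'^{-4}$. The error is less than $1/(2J'^2)$, so this determines $N$ modulo $\mu'J'$. It also keeps $\sum m_jw_j$ modulo $\mu'J'$, and the sum $\Sigma$ of the third entries.

At the end it guesses $\varrho$, and checks that $\Sigma-\varrho-\tilde\Gamma$ lies in $[2/T',\Omega/2]$ modulo $\Omega$. If so, it outputs $\varrho$ and
\[
\big(\mu',\ \ qN+\textstyle\sum m_jw_j\bmod\mu'J',\ \ \Sigma-\varrho\bmod\Omega'\big).
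\]

Let us count the states. The current $m_j$ and two counters take at most $(q+1)^3$ values. The current third entry and $\Sigma$ take $q^2$ values each, and $\tilde\Gamma$ takes $q^4$. Everything else takes at most $GJ'^{9d+2}\le q$ values. The product is at most $q^{13}$.

To prove (ii), let group $j$ consist of $m_j$ receipts of the standard block over $N+w_j$, and use \eqref{honest}.

\emph{Proof of} (i). In group $j$, let $(N_j,\ell_j)$ be a block of least excess. Its excess is at most $C/T$, so $|N_j-T\theta|\le C$ by \eqref{excess}. Each batch has at least $q/(4GJ)$ members. So it contains a block with excess at most $CJ/T$, whose vector is within $C\sqrt J$ of $T\theta$. After subtracting the appropriate $w_j$, all these vectors are congruent to $z$ modulo $J$, and lie at distance less than $J/2$ from $T\theta$. Hence they are all equal to one vector $N$. In particular the $z_{j,\mu}$ are indeed residues of $N$, and $N_j=N+w_j$.

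The output therefore consists of residues of $N'=\sum m_jN_j$ and $\ell'=\sum m_j\ell_j-\varrho$. By linearity of $P_\theta$,
\[
-B\le\ell'-P_\theta(N',T')\le e-\varrho .
\]
It remains to see that $(N',\ell')$ is a block. Since $|N'/T'-\theta|\le C/T$, we have $0\le\|(N',T')\|-P_\theta(N',T')\le Cq/T$. With \eqref{Gamma}, this gives $|\ell'-\tilde\Gamma|\le Cq/T\le\Omega/4$. The final check thus means that $\ell'-\tilde\Gamma\ge2/T'$ as real numbers. Hence $\ell'\ge\Gamma+1/T'\ge\|(N',T')\|$.
\end{proof}

\subsection{Trades}
We now connect the automata. An element of $S_0$ is a receipt of level $0$ (or nothing), together with an \emph{account} in $T_0^{-1}\Z\cap[0,2B_0]$. An element of $S_{k+1}$ is a state of $\mathcal V_k$, together with an account in $T_{k+1}^{-1}\Z\cap[0,2B_k]$.

For each $\theta\in\Theta$ we define \emph{values} $v_\theta$. The value of a receipt of level $k$ is the infimum of the excesses of the blocks having that receipt, truncated above at $2B_k$. The value of a state of $\mathcal V_k$ is the infimum of the total values of the inputs leading to it from the initial state, also truncated at $2B_k$. The value of $s\in S_k$ is that of its receipt or state, plus its account. By \eqref{scales},
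\begin{equation}\label{sizes}
|S_k|\le q_k^{16}\quad(k\ge1),\qquad0\le v_\theta\le2^{-40t_k}\ \text{ on }S_k\quad(k\geq0).
\end{equation}

A \emph{trade of level $k$} replaces a pair in $S_k\times S_{k+1}$ by another pair whose total value is not larger, for every $\theta\in\Theta$.

A \emph{purchase} replaces an element of $S_0$ with account $\sigma$ by a receipt of a standard block $(N,\ell_0(N))$, where $N/T_0\in\Theta$, with account $0$. Its \emph{class} is $\zeta=(N,T_0)$, and its \emph{price} is $\ell=\ell_0(N)-\sigma$. There are finitely many purchases. All have $\ell\ge10$, and
\begin{equation}\label{purchase}
\text{a purchase raises $v_\theta$ by at most }\ell-P_\theta(\zeta).
\end{equation}

A \emph{history} starts from elements $s_k\in S_k$ and consists of finitely many rounds $r=1,2,\dots$. Round $r$ is a purchase, followed by one trade of each level $k$ such that $T_k$ divides $rT_0$, in increasing order of $k$.

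\begin{prop}\label{history}
For every $\theta\in[-1,1]^d$ and every $k$, there is a history whose purchases satisfy $\sum\zeta=(\lfloor T_k\theta\rfloor,T_k)$ and $\sum\ell\le\|\sum\zeta\|+1$.
\end{prop}

\begin{proof}
Consider the following operation on $S_j\times S_{j+1}$. The first member gives up its receipt if $j=0$. If $j\geq1$, it outputs a receipt and credits the refund to its own account. The second member reads this receipt, and transfers to the first the largest multiple of $1/T_j$ contained in its account.

This is a trade, provided the accounts stay in range. Indeed, reading a receipt raises the value of a state by at most the value of the receipt. Also, the value of a state of $\mathcal V_{j-1}$ is at least the refund plus the value of the output. This follows from Lemma \ref{verifier}(i) if the value of the state is less than $2B_{j-1}$, and from $2B_j\le B_{j-1}$ otherwise.

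Apply Lemma \ref{verifier}(ii) repeatedly, from the standard block of level $k$ over $N=\lfloor T_k\theta\rfloor$ down to level $0$. The velocities stay in $\Theta$, because $\sum C/T_j\le1$. Start with empty accounts and initial states, purchase the resulting receipts of level $0$ in order, and use the operation above. The last receipt, of level $k$, is discarded instead of being read.

After a trade of level $j$, the account in $S_{j+1}$ is less than $1/T_j$. Before the next such trade it receives at most $B_j+2B_{j+1}$. So it stays below $2B_j$. Finally, $\sum\ell$ equals $\ell_k(N)$ plus the amounts left in the accounts, and this is at most $\|(N,T_k)\|+1$.
\end{proof}

\section{The stack machine}\label{s:machine}

\subsection{Moves}
There are four \emph{pegs}. A \emph{label} $\la$ consists of a peg $p(\la)$, called its \emph{pointer}, a \emph{request} $r(\la)$, and \emph{data}. A request is either the symbol $*$ or an ordered pair of distinct pegs. The data consist of four symbols, one on each of four \emph{tracks}. Each symbol is a blank, a \emph{head}, or one of $2^{1600}$ \emph{letters}. We write $\la^*$ for $\la$ with its request replaced by $*$.

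Let $D=6410$. There are fewer than $2^D$ labels, so we can assign them distinct vectors $\xi_\la\in\{\pm1\}^D$. A \emph{stack} is a point of $I=[-1,1]^D$, with the sup norm. To \emph{push} $\la$ is to apply $x\mapsto\xi_\la/2+x/4$. A stack \emph{begins with} a word of labels if it lies in the image of $I$ under the corresponding composition of pushes. Stacks beginning with different labels are at distance at least $1/2$. For $x\in I^4$, let $[\la]_jx$ be the result of pushing $\la$ on peg $j$. A \emph{configuration} is a pair $(\la,x)$ with $x\in I^4$, and $\la$ is its \emph{control}.

An \emph{interaction} $(\la,\lb)\to(\la',\lb')$ is a quadruple of labels with $r(\la)=r(\lb')=*$, $p(\lb')=p(\lb)$ and $r(\la')=(l,l')$, such that
\[
\text{either}\quad r(\lb)=*,\ p(\la')=l',\qquad\text{or}\quad r(\lb)=(l,l'),\ p(\la')=l .
\]
The data are unrestricted for now. We call $p(\la)$ the \emph{source peg}. For $x\in I^4$, the interaction gives \emph{moves} of two kinds:
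\begin{align*}
\text{A:}&\quad(\la,\,[\lb]_{p(\la)}x)\to(\la',\,[\lb']_{p(\la')}x),\\
\text{B:}&\quad(\lc,\,[\la]_{j'}[\lb]_{p(\la)}x)\to(\lc^*,\,[\la']_{j'}[\lb']_{p(\la')}x).
\end{align*}
In a B-move we require $r(\lc)=(j,j')$ and $p(\la),p(\la')\notin\{j,j'\}$. The \emph{type} of a move is all of this information except $x$.

A \emph{chain} is a finite sequence of moves in which each final control has the same pointer and request as the next initial control. Thus A-moves and B-moves alternate. The \emph{gaps} of the chain are the distances between the final stacks of a move and the initial stacks of the next. Its \emph{energy} $\mathcal E$ is the sum of their squares. The chain is \emph{exact} if each final configuration is the next initial one.

The pointers arrange the labels in a list. A configuration has \emph{depth $k$}, with \emph{list} $\ls_0,\dots,\ls_k$, if it is of the form
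\[
\big(\ls_0,\ [\ls_1]_{p(\ls_0)}[\ls_2]_{p(\ls_1)}\cdots[\ls_k]_{p(\ls_{k-1})}\,y\big),\qquad y\in I^4 .
\]
Every move is called \emph{$0$-regular}. For $k\ge1$, a move is \emph{$k$-regular} if both its configurations have depth $k$, and one of the following holds.
\begin{enumerate}
\item[(a)] It is a B-move, and the data of $\ls_0,\dots,\ls_{k-1}$ do not change.
\item[(b)] Its interaction is $(\ls_i,\ls_{i+1})\to(\ls_i',\ls_{i+1}')$ for some $i<k$, called the \emph{index}, where primes denote the final list. The data of the other entries do not change, and none of $\ls_1,\dots,\ls_i$ lies on the source peg. Moreover $i=0$ if and only if it is an A-move.
\end{enumerate}

The next two lemmas are proved in the appendix.

\begin{lemma}\label{runs}
For every $k$ there is an exact chain of $2^k$ moves, all $(k+1)$-regular, whose stacks are obtained by pushing labels on $0$, and whose $t$-th move has index equal to the $2$-adic valuation of $t$. The initial data, and the data written by each interaction, can be chosen freely. If $i+L+2<k$, then any $2^{i+L+3}$ consecutive moves include one of index $i$ before which $\ls_{i+1},\dots,\ls_{i+L}$ all point to the source peg.
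\end{lemma}

\begin{lemma}\label{regular}
Suppose that a move of a chain has $4^k$ moves on each side, and that the gaps between all these moves are at most $\eps\le100^{-k}$. Then there is a $k$-regular move of the same type whose initial and final stacks are within $16^k\eps$ of those of the given move.
\end{lemma}

\subsection{The tape}
We attach an infinite \emph{tape} to every configuration $(\ls_0,x)$. Let $\ls_1$ be the label whose vector $\xi$ has the same signs as the stack on peg $p(\ls_0)$. Apply to that stack the inverse of the push of $\ls_1$, and continue with $p(\ls_1)$. \emph{Cell} $i\ge1$ holds the data of $\ls_i$. If at some stage there is no such label, the remaining cells are blank. For a configuration of depth $k$ this procedure recovers the list. Its first $k$ steps are unaffected if the stacks of that configuration move by less than $4^{-k}$.

From now on the control has blank data, and we add to the configuration a \emph{register} holding an element of $S_0$. We regard the register as cell $0$, and include its initial and final contents in the type of a move.

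Put $i_k=t_k-t_0$, and say that cell $i\geq1$ has \emph{level $k$} if $i_{k-1}<i\le i_k$. For each cell $i$ of level $k$ and each $s\in S_k$, choose a \emph{code} $\langle i,s\rangle$ of $L_k$ letters, so that no code is a prefix of another. This is possible: by \eqref{scales} and \eqref{sizes} at most $2^{1281L}$ codes of length $L$ are needed, and one letter can be reserved to end the codes.

The \emph{value of cell $i\geq1$} is the sum of $v_\theta(s)$ over the tracks on which cell $i$ holds a head followed by a code $\langle i,s\rangle$ of that same cell. The value of cell $0$ is that of the register. By \eqref{sizes},
\begin{equation}\label{cell}
0\le\text{value of cell }i\le4\cdot2^{-40(t_0+i)}.
\end{equation}
Put $\Lambda(i)=L_k+1$, where $k$ is the level of cell $i+1$. The values of cells $i$ and $i+1$ depend only on the cells $i,\dots,i+\Lambda(i)$. The function $\Lambda$ is nondecreasing, $\Lambda(i)\le t_0+i$, and $\Lambda(i)=o(i)$.

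We allow only two sorts of moves.
\begin{itemize}
\item In a \emph{plain} move, the register and the data of $\la$ do not change. The data of $\lb$ may change only on tracks where $\la$ is blank, and no head is created or erased.
\item In a \emph{guarded} move, the data of $\la$ and $\lb$ change only by exchanging blanks and heads. The register may change if it is an A-move.
\end{itemize}
Performed on cells $i$ and $i+1$, a plain move changes the value of no cell. A guarded move can change only the values of these two cells.

Fix a type of guarded move. Let $i=0$ if it is an A-move, and let $i\ge1$ be arbitrary otherwise. Consider a word of $\Lambda(i)$ labels that starts with $\lb$ and whose labels all point to the source peg. Place it in the cells from $i+1$ on, and perform the move on cells $i$ and $i+1$. We say that the word is \emph{accepted for $i$} if every new head is followed by a code of its own cell, and the total value of the two cells does not increase, for any $\theta\in\Theta$.

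Let $\mathcal K\subset I$ be the set of stacks beginning with a word accepted for some $i$. By mollification, choose $\chi_i:\R^D\to[0,1]$ that vanishes on $\mathcal K$, equals $1$ at distance at least $4^{-\Lambda(i)}$ from $\mathcal K$, and has $C^r$ norm at most $C_r4^{r\Lambda(i)}$ for every $r$. The \emph{penalty} of the move is
\[
V=\sum_{i\ge0}8\cdot2^{-40(t_0+i)}\chi_i ,
\]
evaluated at the initial stack on the source peg. Since $\Lambda(i)=o(i)$, the function $V$ is $C^\infty$. Plain moves have penalty $0$.

\subsection{Episodes}
An \emph{episode} is a purchase, applied to the register, followed by an exact chain of $T_0$ plain or guarded moves. Its class $\zeta$ and price $\ell$ are those of the purchase. Its penalty $V$ is the sum of the penalties of its moves. In a \emph{chain of episodes}, each episode starts with the control and register with which the previous one ended, but gaps in the stacks are allowed.

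\begin{prop}\label{sound}
Every chain of episodes satisfies
\[
\Big\|\sum\zeta\Big\|\le\sum(\ell+V)+\mathcal E+1 .
\]
\end{prop}

\begin{proof}
The vector $\sum\zeta$ is a positive multiple of $(\theta,1)$ for some $\theta\in\Theta$. Hence $\|\sum\zeta\|=P_\theta(\sum\zeta)$. Let $W$ be the sum of the values of all cells for this $\theta$, so that $0\le W\le1/2$.

For the $t$-th move, let $k=k(t)$ be the largest $k\geq1$ for which the hypothesis of Lemma \ref{regular} holds with $\eps=100^{-k}$, or $0$ if there is none. We claim that this move and the gap following it raise $W$ by at most its penalty plus $8\cdot2^{-20(t_0+k)}$.

Call cell $i$ \emph{visible} if $i+\Lambda(i)<k$. The other cells satisfy $t_0+i\ge(t_0+k)/2$. By \eqref{cell}, their total value is at most $8\cdot2^{-20(t_0+k)}$. This proves the claim if $k=0$. If $k\ge1$, then $(16^k+1)100^{-k}<4^{-k}$. So the first $k$ cells, before the move and after the gap, are those of the $k$-regular move given by Lemma \ref{regular}. We therefore only have to consider a guarded move whose index $i$ is visible, and which raises the total value of cells $i$ and $i+1$.

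Let $u$ be the word $\ls_{i+1}\cdots\ls_{i+\Lambda(i)}$, cut after the first label that does not point to the source peg, if there is one. The source stack of the regular move begins with $u$. Suppose that a word $u'$, accepted for $i'$, is a prefix or an extension of $u$. All labels of $u'$ point to the source peg. So either $u'$ is a prefix of $u$, or $u$ has full length $\Lambda(i)$. For an A-move we have $i'=i=0$. For a B-move, the value increases only if some new head is followed on the tape by a code of its cell. In $u'$ this head is also followed by a code. In both cases above, one of these two codes is a prefix of the other. So they are equal, and again $i'=i$. Then $u'=u$, which contradicts the increase of the value.

Thus $u$ differs from every accepted word at one of its first $\Lambda(i)$ places. The source stack of the regular move is then at distance at least $2\cdot4^{-\Lambda(i)}$ from $\mathcal K$. The actual one is at distance at least $4^{-\Lambda(i)}$. So the penalty is at least $8\cdot2^{-40(t_0+i)}$, which covers the increase by \eqref{cell}. The claim follows.

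At most $10^{4k}\mathcal E$ gaps exceed $100^{-k}$. Hence at most $2\cdot4^k(1+10^{4k}\mathcal E)$ moves have $k(t)<k$, and
\[
\sum_t8\cdot2^{-20(t_0+k(t))}\le\sum_{k\ge0}16\cdot2^{-20(t_0+k)}4^{k+1}\big(1+10^{4k+4}\mathcal E\big)\le\frac{1+\mathcal E}2 .
\]
Adding the changes of $W$ along the chain and using \eqref{purchase}, we get
\[
-\tfrac12\le\sum(\ell-P_\theta(\zeta)+V)+\tfrac12(1+\mathcal E).\qedhere
\]
\end{proof}

\begin{prop}\label{complete}
The purchases of any history are those of a chain of episodes with zero gaps and zero penalties, whose stacks are obtained by pushing labels on $0$.
\end{prop}

\begin{proof}
We use a very long chain given by Lemma \ref{runs}, from time $T_0$ on, and make the $r$-th purchase at time $rT_0$. It remains to choose the data.

Reserve two tracks for the even levels and two for the odd ones. Consider the finitely many $k\geq1$ involved in the history. Between trades, $s_k$ is stored as a head in cell $i_k$ followed by $\langle i_k,s_k\rangle$, on one of its two tracks. Level $k$ will use only the cells in $(i_{k-1},i_{k+1}]$, so levels of the same parity never meet.

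A head can be shifted to an adjacent cell of the same level as follows. Write the new code on the spare track, from right to left, by plain moves. Create the new head and erase the old one in one guarded move. Then erase the old code from left to right by plain moves.

To perform a trade of level $k$, shift the head of $s_{k+1}$ to cell $i_k+1$. Write the two new codes on the spare tracks, exchange the heads in one guarded move, erase the old codes, and shift back. For $k=0$, the guarded move changes the register instead of a head at $i_0$.

This takes at most $20L_{k+1}^2$ operations, with indices $i\in[i_k,i_{k+2})$. For each of them we wait for a move given by the last assertion of Lemma \ref{runs}, with $L=\Lambda(i)$. At a guarded operation the source stack then begins with an accepted word, so the penalty is $0$. Unused moves change no data. Since $i+\Lambda(i)\le i_{k+3}$, the trade lasts at most $20L_{k+1}^22^{i_{k+3}+3}\le4^{t_k}$ moves.

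We perform the trade of level $k$ in round $r$ during the time interval
\[
rT_0+(4^{t_k},\,2\cdot4^{t_k}].
\]
Because $2\cdot4^{t_k}\le4^{t_{k+1}}$ and $2\cdot4^{t_{k+1}}<T_k$, the trades of levels $k$ and $k+1$ do not overlap, and they occur in the order of the history. The same is true of the purchases and the trades of level $0$. Trades whose levels differ by at least $2$ involve different states and different indices, so they can proceed simultaneously. Thus the register follows the history. We stop $T_0$ moves after the last purchase.
\end{proof}

\section{Construction of the Hamiltonian}\label{s:metric}

We take one machine for each of the $d+1$ families of directions in \S\ref{s:verify}. For the sake of Proposition \ref{solutions}, we use two copies of this collection. A \emph{mode} specifies a machine, a control and the content of the register.

There are finitely many types $e$ of episodes. Each has an initial and a final mode, a class $\zeta_e$ and a price $\ell_e\ge10$. Cancelling the labels that are pushed and later removed, we see that the episodes of type $e$ take the stacks $F_e^-(x)$ to $F_e^+(x)$, for $x\in I^4$, where $F_e^\pm$ are compositions of pushes. Their penalty is a smooth function $V_e(x)\ge0$.

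\subsection{A manifold of bounded dimension}
Let $m=4D+3$. Choose affine maps $\vartheta_e$ of $[-1,1]$ onto disjoint subintervals of $[-3/4,3/4]$. For $y=(x,y',y'')\in(-1,1)^{m-1}$, put
\[
\iota_e^-(y)=(F_e^-x,\ \vartheta_ey',\ y''),\qquad\iota_e^+(y)=(F_e^+x,\ y',\ \vartheta_ey'').
\]
The images of the maps $\iota_e^-$ are at mutual distance at least some $\delta_0>0$, and so are those of the maps $\iota_e^+$.

Take a \emph{hub} $\R^{m-1}\times(-1,1)$ for each mode, and a \emph{tube} $(-1,1)^{m-1}\times(0,\ell_e)$ for each $e$. For $s<1$, glue the point $(y,s)$ of the tube to $(\iota_e^-y,s)$ in the hub of the initial mode. For $s>\ell_e-1$, glue it to $(\iota_e^+y,s-\ell_e)$ in the hub of the final mode. The result is a smooth $m$-manifold $U$, on which $ds$ and $\partial_s$ are well defined. Let $Z\subset U$ be the compact union of the sets $[-3/4,3/4]^{m-1}\times[0,\ell_e]$.

Define a smooth map $f:U\to M$ as follows. It sends the hubs to a base point. On tube $e$ it depends only on $s$, and describes a loop of class $\zeta_e$.

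Fix a smooth function $\sigma\ge0$, supported in $(1,2)$, with integral $1$. Let $\eta=ds$ on the hubs, and $\eta=(1+\sigma(s)V_e(x))\,ds$ on tube $e$. Let $g^\perp$ be the Euclidean metric of $\R^{m-1}$ on the hubs. On tube $e$, let it be a convex combination, with weights depending on $s$, of the pullbacks of that metric by $\iota_e^-$ and $\iota_e^+$. For $R>0$ we obtain a smooth Riemannian metric on $U$,
\[
g_R=\eta^2+R^2g^\perp .
\]

\begin{lemma}\label{loops}
If $R$ is large, every closed Lipschitz curve $\gamma$ in $U$ satisfies $\len_{g_R}(\gamma)\ge\|[f\circ\gamma]\|$.
\end{lemma}

\begin{proof}
A \emph{passage} is a subarc of $\gamma$ that crosses the region $1<s<\ell_e-1$ of a tube from one end to the other, forwards or backwards. Number the passages cyclically, and let $e_i$ be their tubes. Then $[f\circ\gamma]=\sum\pm\zeta_{e_i}$. On passage $i$, mark a point where $V_{e_i}$ takes its least value $V_i$ along that passage. Let $\nu$ be the number of \emph{reversals}, that is, pairs of consecutive passages with opposite directions.

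The arc between marks $i$ and $i+1$ visits one hub and crosses no tube completely. The transverse coordinate of that hub extends along the arc by the maps $\iota_e^\pm$. Let $\Delta_i\le2$ be the sup distance between its values at the two marks. The $g^\perp$-length of the arc is at least $\Delta_i/C$, where $C$ now depends on $U$ but not on $R$ or $\gamma$.

We bound $\int|\eta|$ on this arc from below by a number $A_i\in[0,C]$. It is the integral in $s$ of $1+\sigma V_i$ from mark $i$ to the end of its passage, plus the corresponding integral for the start of passage $i+1$, plus $2$ if there is no reversal. Thus $\sum A_i=\sum(\ell_{e_i}+V_i)-2\nu$. For $R$ large, the length of the arc is at least
\[
\sqrt{A_i^2+R^2\Delta_i^2/C^2}\ \ge\ A_i+\max(1,3\delta_0^{-2})\,\Delta_i^2 .
\]

A reversal between two different tubes has $\Delta_i\ge\delta_0$, so the last term is at least $3$. Suppose there are $\nu'$ other reversals. At least $\nu'/3$ of them have no passage in common. Discard both passages of each of these. This does not change $\sum\pm\zeta_{e_i}$, and the discarded prices add up to at least $20\nu'/3\ge3\nu'$. Consequently
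\[
\len_{g_R}(\gamma)\ge\sum_{\text{kept}}(\ell_{e_i}+V_i)+\sum_{\text{no reversal}}\Delta_i^2+\nu .
\]
The kept passages form at most $\nu+1$ consecutive runs of constant direction. Read in increasing $s$, the marks of each run give a chain of episodes with gaps at most the $\Delta_i$. Proposition \ref{sound} now yields $\len_{g_R}(\gamma)\ge\|[f\circ\gamma]\|-1$. Applying this to the iterates of $\gamma$ removes the last term.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We take $n_0=10^9$, which exceeds $(m+2)(m+3)/2$, and we fix $R$ as in Lemma \ref{loops}.

\emph{Embedding.} A relatively compact neighborhood $U_0$ of $Z$ lies in a closed connected $m$-manifold $Y$ to which $f$ and $g_{2R}$ extend smoothly. To see this, double a larger compact smooth domain and take the connected sum of the components. After multiplying $g_0$ by a small constant, which only rescales $a$, the map $f$ is strictly short. Theorem \ref{nash} gives an isometric embedding homotopic to $f$. We regard $Y$ as a submanifold of $M$.

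Let $\rho$ be the distance to $Y$, let $\pi$ be the normal projection onto $Y$, and let $\mathcal N=\pi^{-1}(U_0)\cap\{\rho<\rho_0\}$ with $\rho_0$ small. Write a covector on $U_0$ as $\xi=\xi_0\eta+\xi'$, with $\xi'(\partial_s)=0$, and measure $\xi'$ with $g_{2R}$. Then
\[
|\xi|_{g_{2R}}^2=\xi_0^2+|\xi'|^2,\qquad|\xi|_{g_R}^2=\xi_0^2+4|\xi'|^2 .
\]
On $\mathcal N$, the quadratic form $|\pi^*\xi|^2$ differs from $|\xi|^2_{g_{2R}}$ by $O(\rho)$. Hence
\[
|\pi^*\xi|^2\le|\pi^*\eta|^2\xi_0^2+2C\rho|\xi_0||\xi'|+2|\xi'|^2\le\varphi\,\xi_0^2+3|\xi'|^2\le\varphi\,|\xi|_{g_R}^2,
\]
where $\varphi=|\pi^*\eta|^2+C^2\rho^2$ is smooth and equal to $1$ on $U_0$. So $\pi:(\mathcal N,\varphi g_0)\to(U,g_R)$ does not increase lengths. By Lemma \ref{loops}, every closed curve $\gamma$ in $\mathcal N$ has $\varphi g_0$-length at least $\|[\gamma]\|$.

\emph{The upper bound.} Keep only the finitely many components of $\mathcal N$ that meet $Z$, and fix a point in each. For $F(P)=1$, put
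\[
u_P(x)=\inf_\gamma\Big(\len_{\varphi g_0}(\gamma)-\int_\gamma\omega_P\Big),
\]
where $\gamma$ runs in $\mathcal N$ from the chosen point to $x$. The quantity in brackets is nonnegative on closed curves. Hence $u_P$ is finite, it is locally bounded uniformly in $P$, and it is locally Lipschitz with $|\omega_P+du_P|\le\sqrt\varphi$ almost everywhere.

Let $\chi$ be smooth, compactly supported in $\mathcal N$, and equal to $1$ on an open neighborhood $\mathcal N_1$ of $Z$. There is $C_1$, independent of $P$, such that $|\omega_P+d(\chi u_P)|\le C_1$ almost everywhere on $M$. We choose $C_1$ so that this remains true when $1$ is added to $u_P$ on any of the components. Now take any smooth positive function $a$ with
\begin{equation}\label{choice}
a=1\ \text{ on }Z,\qquad a<\varphi^{-1/2}\ \text{ on }\mathcal N_1\setminus Z,\qquad a<1/C_1\ \text{ on }M\setminus\mathcal N_1 .
\end{equation}
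It exists, because $Z$ is the zero set of a smooth nonnegative function. Then $a|\omega_P+d(\chi u_P)|\le1$ almost everywhere. By homogeneity, $\Hb_a\le F$.

\emph{The lower bound.} Consider a chain of episodes $e_1,\dots,e_r$ given by Proposition \ref{complete}. Its parameters $x_i$ lie in $[-3/4,3/4]^{4D}$. Define
\[
y_r'=0,\quad y_i'=\vartheta_{e_{i+1}}y_{i+1}',\qquad y_1''=0,\quad y_{i+1}''=\vartheta_{e_i}y_i''.
\]
Then $\iota^+_{e_i}(y_i)=\iota^-_{e_{i+1}}(y_{i+1})$, so we obtain an integral curve $\gamma$ of $\partial_s$ contained in $Z$. The penalties vanish, so its length for $a^{-2}g_0$ is $\sum\ell$. Since the embedding is homotopic to $f$, we have $\int_\gamma\omega_P=P(\sum\zeta)+O(1)$.

Given $P\neq0$, apply this to the histories of Proposition \ref{history}, for a direction $v$ with $P(v)=F(P)\|v\|$, reversing the curves if necessary. We find curves $\gamma_k$ in $Z$ with
\begin{equation}\label{calibrated}
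\len(\gamma_k)\to+\infty,\qquad\int_{\gamma_k}\omega_P\ge F(P)\len(\gamma_k)-O(1).
\end{equation}
By \eqref{dominated}, $\Hb_a(P)\ge F(P)$. This completes the proof.\qed

\medskip
If the conformal class is free, we can embed $Y$ by Whitney's theorem and choose $g_0$ to extend its metric. This needs only $n\ge2m+1=51287$.

\section{Critical solutions and norms of finite smoothness}\label{s:last}

\begin{proof}[Proof of Proposition \ref{solutions}]
Let $F(P)=1$. Squaring both sides of \eqref{critical} changes neither its solutions nor its subsolutions, and makes the Hamiltonian superlinear. Let $\mathcal A$ be the projected Aubry set and $h$ the Peierls barrier. We use the following facts; see \cite{FS} and Appendix B of the preprint version of \cite{DFIZ}.
\begin{itemize}
\item No critical subsolution is strict near a point of $\mathcal A$, and there is one that is $C^1$ and strict outside $\mathcal A$.
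\item Each function $h(y,\cdot)$ is a solution, and $h(y,y)=0$ for $y\in\mathcal A$.
\item If $h(y_1,y_2)+h(y_2,y_1)=0$, then the difference of two critical subsolutions takes the same value at $y_1$ and $y_2$.
\end{itemize}

By \eqref{choice}, the subsolution $\chi u_P$ is strict near every point outside $Z$. So $\mathcal A\subset Z\subset Y$, which is (i).

Write $Z=Z_1\cup Z_2$, according to the two copies of the machines. Each $Z_j$ contains curves satisfying \eqref{calibrated}. So no critical subsolution is $C^1$ and strict near $Z_j$, and there are points $y_j\in\mathcal A\cap Z_j$. Adding $1$ to $u_P$ on the components of the second copy gives another critical subsolution. Hence $h(y_1,y_2)+h(y_2,y_1)\ne0$. It follows that $h(y_1,\cdot)-h(y_2,\cdot)$ takes different values at $y_1$ and $y_2$.

Finally, take a small closed ball $\mathcal B$ disjoint from $Z$. Decrease $a$ in its interior until, for the metric $a^{-2}g_0$, the distance from the center to $\partial\mathcal B$ exceeds the intrinsic diameter $\delta$ of $\partial\mathcal B$. This preserves \eqref{choice}. If $u$ were a $C^1$ solution, a primitive of $\omega_P+du$ on $\mathcal B$ would have a continuous gradient of norm $1$. Its oscillation on $\partial\mathcal B$ would then be at most $\delta$. Following an integral curve of the gradient from the center, in both directions, shows that this oscillation exceeds $2\delta$. This is a contradiction.
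\end{proof}

\begin{proof}[Proof of Proposition \ref{meagre}]
We use the entropy estimates of \cite{KT}, in the manner of Vitushkin. Fix an integer $r>nk/d$. Let $\mathcal G_j$ be the set of metrics $g\ge g_0/j$ with $C^r$ norm at most $j$. It can be covered by $\exp(C\eps^{-n/r})$ uniform balls of radius $\eps$. The restriction of the dual stable norm to the unit sphere of $\R^{d+1}$ is a Lipschitz function of $g\in\mathcal G_j$, for the uniform distances. So the uniform closure of the image of $\mathcal G_j$ satisfies the same bound.

On the other hand, a nonempty $C^k$-open set of even functions on that sphere requires at least $\exp(c\,\eps^{-d/k})$ such balls. The image of $\mathcal G_j$ is therefore nowhere dense for the $C^k$ topology. Every smooth metric belongs to some $\mathcal G_j$.
\end{proof}

\appendix
\section{Orbits of the stack machine}

Both lemmas of \S\ref{s:machine} rest on the fact that two moves of the machine simulate one move on the rest of the list.

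Consider a move $(\lb,y)\to(\lb'',y')$, and a label $\lc$ with $r(\lc)=(l,l')$. We say that $\lc$ \emph{fits} the move in either of two cases:
\begin{itemize}
\item it is an A-move, $p(\lc)=l'$, and $p(\lb),p(\lb'')\notin\{l,l'\}$;
\item it is a B-move, $p(\lc)=l$, and $r(\lb)=(l,l')$.
\end{itemize}
Since there are four pegs, some label fits any given move. If $\lc$ fits, then
\[
(\lc,\ [\lb^*]_{p(\lc)}\,y)\to(\lc^*,\ [\lb'']_{p(\lc)}\,y')
\]
is a B-move with the same interaction, which we call the \emph{lift}. In the first case this is the definition of a B-move. In the second, $\lb''=\lb^*$ and the move does not touch peg $l$. In both cases $p(\lc)$ is not the source peg. It follows that the lift of a $k$-regular move is $(k+1)$-regular, and that the index, when defined, increases by $1$.

\begin{proof}[Proof of Lemma \ref{runs}]
The data play no role in the definition of a move, so we take them blank during the construction and choose them afterwards. For $k=0$, take one A-move with $x=0$.

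Given the chain for $k$, replace each of its moves $(\lb,y)\to(\lb'',y')$ by two moves. Choose $\lc$ fitting it. From $(\la,[\lb]_{p(\la)}y)$, where $r(\la)=*$, make the A-move with interaction $(\la,\lb)\to(\lc,\lb^*)$. Then make the lift. The final configuration has the form needed to continue, with $\la=\lc^*$. In the new chain, the odd moves have index $0$, and the index of move $2t$ exceeds by $1$ that of the old move $t$. This gives the chain for $k+1$.

The same induction shows that, in a B-move of index $j$ whose control has request $(l,l')$, the entries $\ls_1,\dots,\ls_{j-1}$ all lie on peg $l$. Now let $t>0$ be a multiple of $2^{i+L+2}$. After move $t$, the entries $\ls_{i+1},\dots,\ls_{i+L+1}$ lie on one peg. The next $2^i-1$ moves have indices less than $i$, and do not displace them. So move $t+2^i$, which has index $i$, has the required property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{regular}]
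The case $k=0$ is trivial. Assume the lemma for $k$, and its hypothesis for $k+1$. Group the moves under consideration into pairs, each made of an A-move and the following B-move. There are at least $4^k$ complete pairs on each side of the pair containing the given move.

Consider one pair. Let its A-move be
\[
(\la,[\lb]_{p(\la)}x)\to(\la',[\lb']_{p(\la')}x),
\]
and let its B-move have control $\lc$. Then $p(\lc)=p(\la')$ and $r(\lc)=r(\la')=(l,l')$. Let $\hat\lb$ be $\lb'$ with the request of $\lb$.

If $r(\lb)=*$, then $p(\lc)=l'$. Since $\eps<1/2$, the label that the B-move finds on peg $l'$ is $\lb'=\hat\lb$. So the B-move is the lift of an A-move starting from $(\hat\lb,y)$, with $|x-y|\le4\eps$.

If $r(\lb)=(l,l')$, then $p(\lc)=l$, and the B-move does not touch peg $l$. Replace its stack on that peg by the one left there by the A-move. This is a change of at most $\eps$. The B-move becomes the lift of a B-move starting from $(\hat\lb,y)$, with $|x-y|\le\eps$.

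In both cases we have a \emph{derived move} $(\hat\lb,y)\to(\lb'',y')$. The next pair starts from stacks $[\lb_1]_{p(\lc)}x_1$ that are within $2\eps<1/2$ of $[\lb'']_{p(\lc)}y'$. Hence $\lb_1=\lb''$ and $|x_1-y'|\le8\eps$. The derived moves therefore form a chain with gaps at most $12\eps\le100^{-k}$. By induction, the derived move of the central pair is within $12\cdot16^k\eps$ of a $k$-regular move of the same type, starting from $(\hat\lb,\tilde y)$.

If the given move is the B-move of that pair, take the lift of this regular move. If it is the A-move, replace $x$ by $\tilde y$. Since $\lb$, $\lb'$ and $\hat\lb$ have the same pointer, this gives a $(k+1)$-regular move of index $0$. In either case the stacks change by at most $(4+12\cdot16^k)\eps\le16^{k+1}\eps$.
\end{proof}

\end{document}
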